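# Exact Macroscopic Dynamics in Imaginary Time and Vanishing Critical Velocity for the Bose Gas at Fixed Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ bosons with a repulsive pair potential on a three-dimensional torus of side $L$. The limit $L\to\infty$ is taken at fixed density and coupling, neither of which has to be small or large. We determine the imaginary-time propagator at times of order $L$, and the ground-state wave function, to the leading exponential order $NL$. Both are governed by the action of a compressible fluid whose equation of state is the exact ground-state energy. This yields an imaginary-time hydrodynamic limit without any ergodic hypothesis, a large deviation principle for the ground state, and the thermodynamic speed of sound. The Hartree action is recovered in a subsequent high-density limit. We also prove that Landau's critical velocity vanishes in the thermodynamic limit, contrary to a conjecture of Cornean, Dereziński and Ziń.

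*Keywords: Many-Body Hamiltonians, Thermodynamic Limit, Hydrodynamic Limit, Large Deviations, Landau Criterion.*

*MSC 2020: 81V70; 81V73; 82B10; 82C10; 60F10.*

## 1. Introduction

Effective equations for many bosons are usually derived in a limit that makes the interaction weak or the gas dilute. Ferretti and Koskinen [1] proposed to take the thermodynamic limit first. They chose the coupling constant equal to the inverse of the density $\varrho$, so that Bogoliubov's speed of sound stays of order one, and obtained the Hartree equation by letting $\varrho\to\infty$ afterwards. Ferretti [2] extended the result to every compact time interval.

Two questions lie behind this programme. The first is whether an exact macroscopic description exists at *fixed* density; this is left aside in [1] as the full thermodynamic problem. The second concerns the speed of sound that motivates the scaling. Does it survive in infinite volume, and is the excitation spectrum bounded below by a linear function of the momentum?

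*Our contribution.* We answer the first question for the imaginary-time evolution and for the ground state, at every density and coupling strength. The thermodynamic speed of sound appears exactly in the answer. We then show that no linear lower bound on the spectrum holds for all momenta.

### 1.1. The Model

Let $\Lambda_L=\mathbb R^3/L\mathbb Z^3$, fix $\varrho\ge1$, and put $N=\lceil\varrho L^3\rceil$. For $X=(x_1,\dots,x_N)\in\Lambda_L^N$ we consider

$$
H_L=-\sum_{j=1}^N\Delta_{x_j}+\mathcal V_L(X),\qquad \mathcal V_L(X)=\frac1\varrho\sum_{i<j}\ \sum_{z\in\mathbb Z^3}V(x_i-x_j+zL).
$$

**Assumption 1.** The potential $V$ is continuous and radial, $V(0)>0$, and $0\le V(x)\le C(1+|x|)^{-3-\delta}$ for some $\delta>0$. We write $\mathfrak b=\int V$.

This is the Hamiltonian of [1]. Since $V$ may be arbitrarily large, any density and any coupling can be brought into this form by a change of units.

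The ground state $\Psi_L$, with $\|\Psi_L\|_2=1$ and energy $E_L$, is unique and positive. It is therefore symmetric and translation invariant. Let $\mathsf k_t(X,Y)$ be the kernel of $e^{-tH_L}$ on $L^2(\Lambda_L^N)$. The bosonic propagator is

$$
\mathsf K_t(X,Y)=\frac1{N!}\sum_{\pi\in\mathfrak S_N}\mathsf k_t(X,\pi Y).
$$

**Comparison with Existing Literature.** Unlike [1, 2], we do not need the second limit $\varrho\to\infty$, and we reach times of order $L$. Our evolution is, however, in imaginary time.

The Bogoliubov spectrum was established in the mean-field regime by Seiringer [3]. For $H_L$ it was established by Dereziński and Napiórkowski [4], with $L$ bounded by a power of $\varrho$. Our spectral result is uniform in $L$.

Condensation in the thermodynamic limit has recently been proved for dilute hard spheres [5]. We neither assume nor prove condensation.

### 1.2. Background and Related Works

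**Hydrodynamics.** Nachtergaele and Yau [6] derived the Euler equations for fermions under an ergodic hypothesis and cutoff assumptions. For bosons, the derivations [7, 8] combine a mean-field or Gross–Pitaevskii scaling with a semiclassical limit.

**Imaginary time.** Abanov [9] proposed that rare macroscopic fluctuations of a quantum fluid are given by instantons of the hydrodynamic action. The Gaussian long-wavelength form of the ground state is due to Reatto and Chester [10], on heuristic grounds.

Rigorous counterparts are known for Dyson's Brownian motion (Guionnet and Zeitouni [11], following Matytsin [12]) and for dimer models [13, 14]. König [15] describes the interacting Bose gas variationally at positive temperature, on the exponential scale of the volume. We know of no earlier result on the scale $NL$ for an interacting continuum gas in more than one dimension.

**Critical velocity.** Cornean, Dereziński and Ziń [16] conjectured that, in dimension at least two, the excitation spectrum in the thermodynamic limit lies above $c|p|$ for some $c>0$. The mechanism that defeats this bound is Feynman's vortex ring [17], well known in Gross–Pitaevskii theory [18]. What we add is an estimate relative to the exact ground state, uniform in the volume.

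### 1.3. Outline of the Strategy

For the upper bound on $\mathsf K_t$ we use exponential weights in the manner of Davies [19], together with a local density approximation. Convex duality, as in [20, 21], identifies the best weight with the least action.

For the lower bound we let the gas travel in small boxes. Each box moves rigidly for a long time $T$, with its particles in their ground state. We then redistribute the particles among new boxes. The path integral is positive, so each redistribution costs only a factor $e^{-CN}$. There are about $L/T$ of them, and their total cost is negligible on the scale $NL$ as $T\to\infty$. This step takes the place of an ergodic hypothesis.

For the critical velocity we multiply $\Psi_L$ by a vortex ring whose core is so thin that it is almost surely empty.

Section 2 states the results. Section 3 studies the action. Sections 4 and 5 bound the propagator, Section 6 treats the ground state, and Section 7 constructs the rings.

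## 2. Setting and Statement of Results

### 2.1. The Hydrodynamic Action

Let $E^D(m,\ell)$ be the ground-state energy of $m$ particles with pair potential $V/\varrho$ in a cube of side $\ell$, with Dirichlet boundary conditions. It is the same with or without Bose symmetry. The *equation of state* is

$$
e(n)=\lim\frac{E^D(m,\ell)}{\varrho\ell^3},\qquad \ell\to\infty,\quad \frac m{\varrho\ell^3}\to n\ge0. \tag{2.1}
$$

The limit exists along every such sequence, hence locally uniformly in $n$, and $e$ is convex and continuous [22, §3.5]. It is positive for $n>0$ [23]. The condition $V(0)>0$ and product trial states give

$$
\frac{cm^2}{\ell^3}-Cm\le E^D(m,\ell)\le C\Big(\frac m{\ell^2}+\frac{m^2}{\ell^3}\Big),\qquad cn^2-Cn\le e(n)\le\frac{\mathfrak b}2n^2. \tag{2.2}
$$

Let $\mathcal M$ be the compact space of probability measures on $\mathbb T=\Lambda_1$, with the quadratic Wasserstein distance $\mathsf d$. The macroscopic profile of a configuration is $\mu_X=N^{-1}\sum_j\delta_{x_j/L}$.

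**Definition 2.1 (Paths).** A *path* from $\mu$ to $\nu$ in time $\tau$ is a pair $(n,u)$ with $0\le n\in L^2([0,\tau]\times\mathbb T)$ and $\iint n|u|^2<\infty$, such that

$$
\iint n\,(\partial_s\varphi+u\cdot\nabla\varphi)=\int\varphi_\tau\,d\nu-\int\varphi_0\,d\mu\qquad\text{for all smooth }\varphi. \tag{2.3}
$$

Its action is

$$
\mathcal A(n,u)=\iint\Big(\frac14n|u|^2+e(n)\Big).
$$

We write $\mathcal S_\tau(\mu,\nu)$ for the infimum of $\mathcal A$ over such paths. Denoting the uniform measure by $1$, we set

$$
\mathcal I(\nu)=\inf_{\tau>0}\big(\mathcal S_\tau(1,\nu)-\tau e(1)\big).
$$

A path has a continuous representative $s\mapsto n_s\in\mathcal M$, and $\mathsf d(n_s,n_{s'})^2\le|s-s'|\iint n|u|^2$ [24, Ch. 8]. Paths can thus be cut, reversed and concatenated.

**Definition 2.2 (Tempered Configurations).** A sequence $X_L$ is *tempered* if $\mathcal V_L(X_L)/N$ is bounded.

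### 2.2. Main Results

All limits are taken along an arbitrary sequence $L\to\infty$, at fixed $\varrho$.

**Theorem 2.1.** *Let $\tau>0$, $\mu_{X_L}\to\mu$ and $\mu_{Y_L}\to\nu$. Then*

$$
\limsup_{L\to\infty}\frac1{NL}\log\mathsf K_{\tau L}(X_L,Y_L)\le-\mathcal S_\tau(\mu,\nu).
$$

*If $X_L$ and $Y_L$ are tempered, the limit exists and equals $-\mathcal S_\tau(\mu,\nu)$, which is finite.*

For $0<s<\tau$, the configuration of the Feynman–Kac bridge at time $sL$ has the law

$$
\mathbb Q_L(dZ)=\frac{\mathsf K_{sL}(X_L,Z)\,\mathsf K_{(\tau-s)L}(Z,Y_L)}{\mathsf K_{\tau L}(X_L,Y_L)}\,dZ.
$$

**Corollary 2.2.** *Let $X_L$ and $Y_L$ be tempered, with limit profiles $\mu$ and $\nu$. Let $\mathcal O\subset\mathcal M$ be an open set containing $n_s$ for every minimising path. Then $\mathbb Q_L(\mu_Z\notin\mathcal O)\le e^{-cNL}$ for some $c>0$ and all large $L$.*

*Suppose that $(n,2\nabla\varphi)$ is a path from $\mu$ to $\nu$ with $\varphi\in C^2$ and*

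$$
\partial_s\varphi+|\nabla\varphi|^2\in\partial e(n). \tag{2.4}
$$

*Then it is the only minimiser, so $\mu_Z$ concentrates at $n_s$.*

**Remark 2.1.** Where $e$ is smooth, (2.3) and (2.4) give

$$
\partial_sn+\operatorname{div}(nu)=0,\qquad\partial_su+u\cdot\nabla u=2\nabla e'(n).
$$

These are the compressible Euler equations for particles of mass $1/2$, with the exact ground-state pressure $ne'(n)-e(n)$, after the substitution $s=it$.

**Theorem 2.3.** *Let $\mu_{Y_L}\to\nu$.*

*(i) If $Y_L$ is tempered, then*

$$
\lim_{L\to\infty}\frac1{NL}\log\Psi_L(Y_L)=-\mathcal I(\nu).
$$

*(ii) Let $\Phi_L$ be normalised symmetric states in the spectral subspaces $\{H_L\le E_L+\varepsilon_LN\}$, with $\varepsilon_L\to0$. Then*

$$
\limsup_{L\to\infty}\frac1{NL}\log\ \sup_{t\in\mathbb R}\big|(e^{-itH_L}\Phi_L)(Y_L)\big|\le-\mathcal I(\nu).
$$

**Corollary 2.4.** *Under $\Psi_L^2\,dX$, the profile $\mu_X$ satisfies a large deviation principle with speed $NL$ and rate function $2\mathcal I$.*

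*Let $B_r\subset\mathbb T$ be an open ball of radius $r$, and put $J(r)=\min\{2\mathcal I(\nu):\nu(B_r)=0\}$. Then $0<J(r)<\infty$ for $0<r<1/2$. For all but countably many such $r$, the probability that $LB_r$ contains no particle is $e^{-NL(J(r)+o(1))}$.*

**Proposition 2.5.** *(i) Suppose that $e$ has a second-order expansion at $1$, and put $c_s=\sqrt{2e''(1)}$. Let $g=\sum_{k\in2\pi\mathbb Z^3\setminus\{0\}}g_ke^{ik\cdot y}$ be a real trigonometric polynomial. Then*

$$
\lim_{\eta\to0}\frac{\mathcal I(1+\eta g)}{\eta^2}=\sum_k\frac{c_s}{4|k|}\,|g_k|^2 .
$$

*(ii) Suppose that $\hat V\ge0$. Define $\mathcal S^{\mathrm H}_\tau$ and $\mathcal I^{\mathrm H}$ using the Hartree equation of state $\mathfrak bn^2/2$. Then*

$$
\mathcal S^{\mathrm H}_\tau-\frac{\tau V(0)}{2\varrho}\le\mathcal S_\tau\le\mathcal S^{\mathrm H}_\tau ,
$$

*and $\mathcal I\to\mathcal I^{\mathrm H}$ pointwise as $\varrho\to\infty$.*

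**Remark 2.2.** By convexity, the hypothesis of (i) holds at almost every density when the coupling is kept fixed. Together with Theorem 2.3, part (i) is the Reatto–Chester form of the ground state for macroscopic amplitudes. The Hartree equation of state gives Bogoliubov's value $c_s=\sqrt{2\mathfrak b}$.

Finally, let $E_L(p)$ be the lowest bosonic eigenvalue of $H_L$ with total momentum $p\in\frac{2\pi}L\mathbb Z^3$, and define

$$
\epsilon(p)=\lim_{\kappa\downarrow0}\ \liminf_{L\to\infty}\ \inf_{|p'-p|<\kappa}\big(E_L(p')-E_L\big).
$$

**Theorem 2.6.** *There are constants $c,C>0$, depending only on $V$, with the following property. For all $R\ge C\log(2\varrho)$ and $L\ge8R$ there is a momentum $p$ such that*

$$
c\varrho R^2\le|p|\le C\varrho R^2,\qquad E_L(p)-E_L\le C\varrho R\log(\varrho R).
$$

*Consequently, $\inf_{p\ne0}\epsilon(p)/|p|=0$ at every density.*

**Remark 2.3.** Take $R$ to be a large multiple of $\log\varrho$. For $\hat V\ge0$, the spectrum then falls below Bogoliubov's prediction already at momenta of order $\varrho\log^2\varrho$.

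**Conclusion.** At fixed density, the macroscopic imaginary-time dynamics and the ground state are those of a compressible fluid with the exact equation of state. The speed of sound of this fluid does not bound the spectrum from below. Two problems are *not* solved here: the real-time hydrodynamic limit at fixed density, and a linear lower bound on $\epsilon(p)$ for small $p$. Theorem 2.6 does not exclude the latter.

**Notation Adopted.**

- The Legendre transform of $e$ is $e^*(w)=\sup_{n\ge0}(wn-e(n))$.
- We fix $w_1\in\partial e(1)$ and put $\bar e(n)=e(n)-e(1)-w_1(n-1)\ge0$. Paths have unit mass, so the least action computed with $\bar e$ is $\bar{\mathcal S}_\tau=\mathcal S_\tau-\tau e(1)$.
- Constants never depend on $L$. Outside Section 7 they may depend on $\varrho$.
- Factors $N!$ and $L^{3N}$ are $e^{o(NL)}$.

## 3. Properties of the Action

For smooth $\varphi$ on $[0,\tau]\times\mathbb T$, put

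$$
W_\varphi=\partial_s\varphi+|\nabla\varphi|^2,\qquad D(\varphi)=\int\varphi_\tau\,d\nu-\int\varphi_0\,d\mu-\iint e^*(W_\varphi).
$$

By (2.3), every path from $\mu$ to $\nu$ satisfies

$$
\mathcal A(n,u)=D(\varphi)+\frac14\iint n|u-2\nabla\varphi|^2+\iint\big(e(n)+e^*(W_\varphi)-nW_\varphi\big). \tag{3.1}
$$

Both integrals on the right are non-negative.

**Lemma 3.1.** *One has $\mathcal S_\tau(\mu,\nu)=\sup_\varphi D(\varphi)$. Hence $\mathcal S_\tau$ is lower semicontinuous. When it is finite, a minimising path exists.*

*Proof.* For $0\le n\in L^2([0,\tau]\times\mathbb T)$, define

$$
\mathcal L(n,\varphi)=\iint e(n)+\lambda_n(\varphi)-\iint n|\nabla\varphi|^2,\qquad \lambda_n(\varphi)=\int\varphi_\tau\,d\nu-\int\varphi_0\,d\mu-\iint n\,\partial_s\varphi .
$$

Pointwise minimisation gives $\inf_n\mathcal L(n,\varphi)=D(\varphi)$.

If $\sup_\varphi\mathcal L(n,\varphi)$ is finite, then $\lambda_n$ is bounded with respect to the seminorm $(\iint n|\nabla\varphi|^2)^{1/2}$. The Riesz theorem then gives a field $u$ satisfying (2.3), with $\mathcal A(n,u)=\sup_\varphi\mathcal L(n,\varphi)$. Conversely, every admissible $u$ has action at least this supremum. Thus $\mathcal S_\tau=\inf_n\sup_\varphi\mathcal L$.

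The function $\mathcal L$ is concave in $\varphi$. In $n$ it is convex and, by (2.2), has weakly compact sublevel sets. This gives the existence of a minimiser.

Now let $a<\mathcal S_\tau$. The compact sets $\{n:\mathcal L(n,\varphi)\le a\}$ have empty intersection, so finitely many of them do, say for $\varphi_1,\dots,\varphi_q$. By separation in $\mathbb R^q$, some convex combination satisfies $\sum_i\alpha_i\mathcal L(n,\varphi_i)\ge a$ for all $n$. Concavity yields $D(\sum_i\alpha_i\varphi_i)\ge a$. The opposite inequality follows from (3.1). ∎

Put $\mathcal I_\tau(\nu)=\min_{\mu\in\mathcal M}\bar{\mathcal S}_\tau(\mu,\nu)$. This function is lower semicontinuous.

**Lemma 3.2.**

*(i) If $m\in L^2(\mathbb T)$ is a probability density and $\beta=\int\bar e(m)$, then $\bar{\mathcal S}_\tau(1,m)\le C(1+\beta)/\tau+\tau\beta$.*

*(ii) One has $\mathcal I=\sup_\tau\mathcal I_\tau$. In particular, $\mathcal I$ is lower semicontinuous.*

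*(iii) If $\mathcal I(\nu)=0$, then $\nu\in L^2$ and $\int\bar e(\nu)=0$.*

*Proof.* (i) Let $\sigma(s)=1-(1-s/\tau)^2$, and take

$$
n=1+\sigma(m-1),\qquad nu=\dot\sigma\,\nabla(-\Delta)^{-1}(m-1).
$$

Since $n\ge1-\sigma$ and $\dot\sigma^2/(1-\sigma)=4/\tau^2$, the kinetic action is at most $\|m\|_2^2/\tau$. By (2.2), this is at most $C(1+\beta)/\tau$. Convexity gives $\int\bar e(n_s)\le\beta$.

(ii) A path starting at $1$ can be lengthened at no cost by waiting there, and it can be shortened by discarding its beginning. Hence $\mathcal I_\tau\le\mathcal I$.

Suppose that $A=\sup_\tau\mathcal I_\tau(\nu)$ is finite, and let $\tau\ge1$. A minimiser for $\mathcal I_\tau(\nu)$ has $\int\bar e(n_s)\le A/\tau$ at some time $s$. Replace the part before $s$ by the path in (i), with duration $\sqrt\tau$. This gives $\mathcal I(\nu)\le A+C(1+A)/\sqrt\tau$. Let $\tau\to\infty$.

(iii) Take paths from $1$ to $\nu$, of duration at least one, whose actions $A_i$ computed with $\bar e$ tend to zero. During the last unit of time, each passes through a density $m_i$ with $\int\bar e(m_i)\le A_i$ and $\mathsf d(m_i,\nu)^2\le4A_i$. The $m_i$ are bounded in $L^2$, and weak lower semicontinuity gives the claim. ∎

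## 4. Upper Bound on the Propagator

**Lemma 4.1.** *Uniformly for $W$ in a bounded set of Lipschitz functions on $\mathbb T$,*

$$
H_L-\sum_jW(x_j/L)\ \ge\ -N\Big(\int e^*(W)+o(1)\Big).
$$

*Proof.* Fix a large $\ell$, and tile $\Lambda_L$ by equal cubes $Q$ whose side tends to $\ell$ as $L\to\infty$. Choose a partition of unity $\sum_Q\chi_Q^2=1$ with $\sum_Q|\nabla\chi_Q|^2\le C/\ell$. We may take $\chi_Q$ supported in the concentric cube of side $\ell_+=\ell+2\sqrt\ell$.

The products $\prod_j\chi_{Q_j}(x_j)$ form a quadratic partition of unity on $\Lambda_L^N$. The IMS localisation error is at most $CN/\ell$.

In each localised piece, discard the interactions between particles with different labels $Q_j$, and those with periodic images. This is allowed because $V\ge0$. Replace $W$ by its value $W_Q$ at the centre of each cube, at a cost $O(N\ell/L)$. What remains is bounded below by

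$$
-\sum_Q\ \sup_m\big(mW_Q-E^D(m,\ell_+)\big).
$$

By (2.2), each supremum is attained at a bounded density. By (2.1), it is therefore at most $\varrho\ell_+^3(e^*(W_Q)+o(1))$ as $\ell\to\infty$, uniformly in $Q$. Let $L\to\infty$ and then $\ell\to\infty$. ∎

Taking $W=w_1$ gives $\liminf E_L/N\ge e(1)$.

For the converse, fix $\theta$ with $3/(3+\delta)<\theta<1$. Use as trial state the Dirichlet ground state in a cube of side $L-L^\theta$. Its interaction with periodic images is $O(N^2L^{-\theta(3+\delta)})=o(N)$. Hence

$$
E_L/N\to e(1). \tag{4.1}
$$

*Proof of the upper bound in Theorem 2.1.* Fix a smooth $\varphi$ and put

$$
\Theta_t(X)=L\sum_j\varphi(t/L,x_j/L)=NL\int\varphi_{t/L}\,d\mu_X .
$$

For $f_t=e^{\Theta_t}e^{-tH_L}f$, differentiation gives

$$
\frac12\frac d{dt}\|f_t\|^2=-\Big\langle f_t,\Big(H_L-\sum_jW_\varphi(t/L,x_j/L)\Big)f_t\Big\rangle .
$$

Lemma 4.1 and Grönwall's inequality imply

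$$
\big\|e^{\Theta_{\tau L-1}}e^{-(\tau L-2)H_L}e^{-\Theta_1}\big\|\le\exp\Big[NL\Big(\iint e^*(W_\varphi)+o(1)\Big)\Big].
$$

The kernel $\mathsf k_1$ is bounded by the free heat kernel. Moreover,

$$
|\Theta_t(X)-\Theta_{t'}(X')|\le C\sum_j|x_j-x_j'|+CN|t-t'|.
$$

Gaussian integration therefore gives

$$
\|e^{\Theta_1}\mathsf k_1(\cdot,X)\|_2\le e^{\Theta_0(X)+CN},\qquad\|e^{-\Theta_{\tau L-1}}\mathsf k_1(\cdot,Y)\|_2\le e^{-\Theta_{\tau L}(Y)+CN}.
$$

Insert these three bounds into $\mathsf k_{\tau L}(X,Y)=\langle\mathsf k_1(\cdot,Y),e^{-(\tau L-2)H_L}\mathsf k_1(\cdot,X)\rangle$. Since $\Theta$ is symmetric, the resulting bound also holds for $\mathsf K$. Thus

$$
\limsup\frac1{NL}\log\mathsf K_{\tau L}(X_L,Y_L)\le-D(\varphi).
$$

Lemma 3.1 completes the proof. ∎

## 5. Lower Bound on the Propagator

Define

$$
\Pi(X)=\sum_{j\ne k}\sum_{z\in\mathbb Z^3}(1+|x_j-x_k+zL|)^{-3-\delta}.
$$

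Tile the torus by small cubes, of side bounded below independently of $L$, within which $V(x-y)\ge V(0)/2$. Let $n_Q$ be their occupation numbers. Then

$$
N+\Pi(X)\ \asymp\ \sum_Qn_Q^2\ \asymp\ N+\varrho\,\mathcal V_L(X), \tag{5.1}
$$

with constants depending only on $V$. Thus a tempered sequence has $\Pi=O(N)$, and its limit profile lies in $L^2$. By Lemma 3.2(i), the least action between two such profiles is finite.

### 5.1. Rearranging the Particles

**Lemma 5.1.** *For $t\ge1$ and all configurations $X,Y$,*

$$
-\log\big(N!\,\mathsf K_t(X,Y)\big)\le\frac{NL^2\,\mathsf d(\mu_X,\mu_Y)^2}{4t}+Ct\big(N+\Pi(X)+\Pi(Y)\big).
$$

*Proof.* We interpolate along an optimal matching, as in McCann's displacement interpolation [25]. Choose labels and lifts to $\mathbb R^3$ that minimise $\sum_j|y_j-x_j|^2$. The minimum is $NL^2\mathsf d(\mu_X,\mu_Y)^2$.

Exchanging two partners cannot lower this sum, so

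$$
(x_j-x_k+zL)\cdot(y_j-y_k+zL)\ge0\qquad\text{for all }j\ne k,\ z\in\mathbb Z^3 .
$$

Along the straight lines from $x_j$ to $y_j$, each separation is therefore at least half the smaller of its initial and final values.

In the Feynman–Kac formula, keep only the trajectories that stay within distance one of these lines. On them $\mathcal V_L\le C(\Pi(X)+\Pi(Y))$. The free weight of the $j$-th trajectory is $e^{-|y_j-x_j|^2/4t}$ times the Dirichlet heat kernel of the unit ball, evaluated at its centre. The latter is at least $e^{-Ct}$. ∎

### 5.2. Transport along a Smooth Path

Let $(n,u)$ be a smooth path on $[s_0,s_1]$ with $n>0$. Choose $y_1(s_0L),\dots,y_N(s_0L)$ independently, so that each $y_j(s_0L)/L$ has density $n_{s_0}$. Transport these points by

$$
\dot y_j(t)=u(t/L,y_j(t)/L).
$$

At each time $t$, the points $y_j(t)/L$ are independent with density $n_{t/L}$. Let $B(t)\subset\Lambda_L^N$ be the product of the unit balls centred at the $y_j(t)$. Its volume is at least one.

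**Proposition 5.2.** *For every $\eta>0$ there are random variables $\mathcal R_L$ such that*

$$
\mathsf k_{(s_1-s_0)L}(Z,Z')\ge e^{-\mathcal R_L}\qquad\text{for all }Z\in B(s_0L),\ Z'\in B(s_1L),
$$

*and $\limsup_L\mathbb E\mathcal R_L/(NL)\le\mathcal A(n,u)+\eta$.*

*Proof.* Fix a large $\ell$ and tile the torus as in Lemma 4.1. Let $Q'\subset Q$ be the concentric cube of side $\ell_-=\ell-\ell^\theta$, with $\theta$ as in Section 4. Divide $[s_0L,s_1L]$ into equal steps, whose length $T$ converges as $L\to\infty$ to a fixed large number. Below, $C_\ell$ may depend on $\ell$ and on the path, but not on $T$ or $L$.

*One step.* Consider a step starting at $t_0$. Assign particle $j$ to the cube $Q$ containing $y_j(t_0)$. Let $m_Q$ be the number of particles assigned to $Q$. Let $n_Q$ and $u_Q$ now denote the values of $n$ and $u$ at the centre of $Q/L$ at time $t_0/L$. For large $L$,

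$$
|y_j(t_0+t)-y_j(t_0)-tu_Q|\le1,\qquad0\le t\le T .
$$

Let $Z\in B(t_0)$ and $Z'\in B(t_0+T)$. In the Feynman–Kac formula for $\mathsf k_T(Z,Z')$, impose two conditions on each particle assigned to $Q$:

- for $1\le t\le T-1$, it stays in the moving cube $Q'+tu_Q$;
- in the first and last unit of time, it stays within distance $C\ell$ of that cube.

In each of the two unit intervals, the free weight is at least $e^{-C_\ell}$ per particle, uniformly in the endpoints. The interaction there is at most $C_\ell\sum_Qm_Q^2$.

Now consider the middle interval. The velocities of two cubes differ by at most $C/L$ times the distance between their centres. For large $L$, distinct cubes and their periodic images therefore remain at least half as far apart as they were initially. Their total mutual interaction is at most $C\ell^{-\theta(3+\delta)}\sum_Qm_Q^2$.

Once this interaction is bounded, the cubes are independent. The interaction within a cube is unchanged by a common translation. By the Cameron–Martin formula, integration over the positions at times $1$ and $T-1$ gives for each cube at least

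$$
e^{-Tm_Q|u_Q|^2/4-C_\ell m_Q}\,\big\langle1,e^{-(T-2)H^D}1\big\rangle ,
$$

where $H^D$ is the Dirichlet Hamiltonian of $m_Q$ particles in $Q'$.

Let $\psi$ be its normalised positive ground state and $E=E^D(m_Q,\ell_-)$. Comparison with the free heat kernel at time one gives $\|\psi\|_\infty\le e^E$. Hence $\|\psi\|_1\ge e^{-E}$, and

$$
\big\langle1,e^{-(T-2)H^D}1\big\rangle\ge e^{-(T-2)E}\|\psi\|_1^2\ge e^{-TE}.
$$

Altogether,

$$
-\log\mathsf k_T(Z,Z')\le\sum_Q\Big[T\Big(E^D(m_Q,\ell_-)+\frac14m_Q|u_Q|^2+C\ell^{-\theta(3+\delta)}m_Q^2\Big)+C_\ell m_Q^2\Big]. \tag{5.2}
$$

*Summation.* Use the semigroup property and restrict each intermediate configuration to the corresponding set $B(t)$. We may then take $\mathcal R_L$ to be the sum of the right-hand sides of (5.2) over all steps.

Each $m_Q$ is binomial with mean $\varrho\ell^3n_Q(1+o(1))$. Thus $m_Q/(\varrho\ell_-^3)-n_Q$ is uniformly small in mean square when $\ell$ and $L$ are large. By (2.1) and the quadratic upper bound in (2.2),

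$$
\mathbb E\,E^D(m_Q,\ell_-)\le\varrho\ell^3\big(e(n_Q)+o(1)\big).
$$

Also $\mathbb E\sum_Qm_Q^2\le C\ell^3N$. Passing from Riemann sums to integrals, we obtain

$$
\limsup_{L\to\infty}\frac{\mathbb E\mathcal R_L}{NL}\le\mathcal A(n,u)+o_{\ell\to\infty}(1)+C\ell^{3-\theta(3+\delta)}+\frac{C_\ell}T .
$$

Since $\theta(3+\delta)>3$, it suffices to choose first $\ell$ and then $T$ large. ∎

### 5.3. Conclusion of the Argument

*Proof of the lower bound in Theorem 2.1.* We know that $\mu,\nu\in L^2$. Take a minimising path and parameters $0<\kappa<\varepsilon<\tau/8$. Modify the pair $(n,nu)$ as follows.

1. Reparametrise it linearly onto $[2\varepsilon,\tau-2\varepsilon]$.
2. Extend it to earlier and later times by $(\mu,0)$ and $(\nu,0)$.
3. Convolve it in space and time with a mollifier of width $\kappa$.
4. Take its convex combination with $(1,0)$, giving the latter weight $\kappa$.

We obtain a smooth positive path $(\tilde n,\tilde u)$ on $[\varepsilon,\tau-\varepsilon]$. The action is convex in $(n,nu)$, so

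$$
\mathcal A(\tilde n,\tilde u)\le\frac\tau{\tau-4\varepsilon}\,\mathcal S_\tau(\mu,\nu)+C\varepsilon .
$$

The endpoints of this path converge to $\mu$ and $\nu$ as $\kappa\to0$. Their $L^2$ norms are at most those of $\mu$ and $\nu$.

Apply Proposition 5.2 to this path. Use Lemma 5.1, with $t=\varepsilon L$, to join $X_L$ to $B(\varepsilon L)$ and $B((\tau-\varepsilon)L)$ to $Y_L$.

For the random configuration $y(\varepsilon L)$, independence and Young's inequality give $\mathbb E\Pi\le CN\|\tilde n_\varepsilon\|_2^2$. Its profile converges to $\tilde n_\varepsilon$ in mean square for $\mathsf d$. Moving each point by at most one changes $\Pi$ by a bounded factor and the profile by at most $1/L$. The same statements hold at the other end.

Combine the three bounds by the semigroup property, take logarithms, and average over the random points. Since $\eta$ is arbitrary,

$$
\limsup_{L\to\infty}\frac{-\log\mathsf K_{\tau L}(X_L,Y_L)}{NL}\le\mathcal A(\tilde n,\tilde u)+\frac{\mathsf d(\mu,\tilde n_\varepsilon)^2+\mathsf d(\nu,\tilde n_{\tau-\varepsilon})^2}{4\varepsilon}+C\varepsilon .
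$$

Here $C$ does not depend on $\kappa$ or $\varepsilon$. Let $\kappa\to0$ and then $\varepsilon\to0$. ∎

*Proof of Corollary 2.2.* The function $m\mapsto\mathcal S_s(\mu,m)+\mathcal S_{\tau-s}(m,\nu)$ is lower semicontinuous. It exceeds $\mathcal S_\tau(\mu,\nu)$ unless $m$ is the value at time $s$ of a minimiser. Its minimum over the compact complement of $\mathcal O$ is therefore strictly larger than $\mathcal S_\tau(\mu,\nu)$.

Bound the numerator of $\mathbb Q_L(\mu_Z\notin\mathcal O)$ by $L^{3N}$ times the supremum of its integrand. The upper bound of Theorem 2.1 applies to near-maximisers along convergent subsequences. The lower bound applies to the denominator. This proves the first claim.

Under (2.4), identity (3.1), which extends to $\varphi\in C^2$, shows that the given path has action $D(\varphi)$. It is therefore minimising, and every minimiser has velocity $2\nabla\varphi$ on its support. The continuity equation with this Lipschitz velocity has a unique solution starting from $\mu$. ∎

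## 6. The Ground State

*Proof of Theorem 2.3.* We start with (ii). Write $\Phi=e^{-itH_L}\Phi_L$ as $e^{-\tau LH_L}(e^{\tau LH_L}\Phi)$. The Cauchy–Schwarz inequality gives

$$
|\Phi(Y_L)|\le e^{\tau L(E_L+\varepsilon_LN)}L^{3N/2}\sup_X\mathsf K_{\tau L}(X,Y_L),
$$

uniformly in $t$. By (4.1), the compactness of $\mathcal M$ and Theorem 2.1, the upper limit in (ii) is at most $-\mathcal I_\tau(\nu)$. Lemma 3.2(ii) proves (ii), and with it the upper bound in (i).

For the lower bound, note that $\int\mathcal V_L\Psi_L^2\le E_L\le\mathfrak bN$. Hence the set

$$
G_L=\big\{X:\mathcal V_L(X)\le2\mathfrak bN,\ \Psi_L(X)\ge\tfrac12L^{-3N/2}\big\}
$$

has ground-state probability at least $1/4$. Comparison with the free heat kernel gives $\|\Psi_L\|_\infty\le e^{CN}$. Thus $\int_{G_L}\Psi_L\ge e^{-CN}$, and

$$
\Psi_L(Y_L)\ge e^{\tau LE_L-CN}\inf_{X\in G_L}\mathsf K_{\tau L}(X,Y_L).
$$

Choose $X_L\in G_L$ attaining this infimum up to a factor two. This sequence is tempered. Along any subsequence on which $\mu_{X_L}\to m$, the upper bound already proved forces $\mathcal I(m)=0$, because $\Psi_L(X_L)\ge e^{-o(NL)}$.

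Parts (iii) and (i) of Lemma 3.2 then give $\bar{\mathcal S}_{\tau_1}(m,1)\le C/\tau_1$, with $C$ independent of $m$. Take $\tau=\tau_1+\tau_2$. By Theorem 2.1 and (4.1),

$$
\liminf_{L\to\infty}\frac1{NL}\log\Psi_L(Y_L)\ge-\frac C{\tau_1}-\bar{\mathcal S}_{\tau_2}(1,\nu).
$$

Let $\tau_1\to\infty$ and optimise over $\tau_2$. ∎

*Proof of Corollary 2.4.* The upper bound for closed sets follows from Theorem 2.3(ii) and compactness, since the volume factor $L^{3N}$ is negligible.

Let $\nu$ belong to a given open set. Spatial mollification does not increase $\mathcal I$, so we may assume that $\nu$ is smooth. Independent sampling produces a tempered sequence $Y_L$ with limit profile $\nu$. All configurations obtained by moving each point by at most one are uniformly tempered and have the same limit. They fill a set of volume at least one, so Theorem 2.3(i) gives the lower bound.

The condition $\nu(B_r)=0$ is closed. The upper exponential rate of the void probability is therefore at most $-J(r)$. If $\nu(B_{r'})=0$ for some $r'>r$, the preceding construction can be kept outside $LB_r$. The lower rate is therefore at least $-J(r+)$. The function $J$ is monotone, so it has at most countably many discontinuities.

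Lemma 3.2(i) shows that $J$ is finite. If $J(r)=0$, Lemma 3.2(iii) gives $\bar e(0)=0$. Then $e$ is linear on $[0,1]$, which contradicts $0<e(n)\le\mathfrak bn^2/2$. ∎

*Proof of Proposition 2.5.* (i) First let $c_s>0$. On $[0,\tau]$ take

$$
n=1+\eta\sum_kg_k\frac{\sinh(c_s|k|s)}{\sinh(c_s|k|\tau)}e^{ik\cdot y},\qquad nu=\nabla(-\Delta)^{-1}\partial_sn .
$$

Since $\bar e(1+x)=c_s^2x^2/4+o(x^2)$, the action computed with $\bar e$ is

$$
\eta^2\sum_k\frac{c_s\coth(c_s|k|\tau)}{4|k|}|g_k|^2+o(\eta^2).
$$

Letting $\eta\to0$ and then $\tau\to\infty$ proves the upper bound. If $c_s=0$, linear interpolation in time gives the upper bound zero, which suffices because $\mathcal I\ge0$.

For the lower bound when $c_s>0$, parametrise paths by $s\in[-\tau,0]$. Apply (3.1), with $\bar e$ in place of $e$, to

$$
\varphi=\eta\sum_k\frac{c_s}{2|k|}\,g_k\,e^{c_s|k|s+ik\cdot y}.
$$

The Legendre transform satisfies $\bar e^*(w)=w+w^2/c_s^2+o(w^2)$, and $\varphi$ has zero spatial mean. Uniformly in $\tau$, the action is therefore at least

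$$
\eta\int\varphi_0\,g-(1+o(1))\int_{-\infty}^0\!\int\Big(|\nabla\varphi|^2+\frac{(\partial_s\varphi)^2}{c_s^2}\Big)=\eta^2\sum_k\frac{c_s}{4|k|}|g_k|^2+o(\eta^2).
$$

(ii) If $\hat V\ge0$, discard the non-zero Fourier modes of the interaction on the torus and subtract the diagonal terms. Combined with (4.1), whose proof applies at every density, this gives

$$
\frac{\mathfrak b}2n^2-\frac{V(0)}{2\varrho}n\le e(n)\le\frac{\mathfrak b}2n^2 .
$$

The bounds on $\mathcal S_\tau$ follow, because paths have unit mass. With the same notation for the Hartree quantities, we get

$$
\mathcal I^{\mathrm H}_\tau(\nu)-\frac{\tau V(0)}{2\varrho}\le\mathcal I(\nu)\le\bar{\mathcal S}^{\mathrm H}_\tau(1,\nu)+\frac{\tau V(0)}{2\varrho}.
$$

Let $\varrho\to\infty$ and optimise each side over $\tau$, using Lemma 3.2(ii) for the Hartree action. ∎

## 7. Vortex Rings in the Thermodynamic Limit

In this section constants depend only on $V$, and $\mathbb E$ denotes expectation with respect to $\Psi_L^2\,dX$.

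**Lemma 7.1.** *If $h\ge0$ is supported in a unit cube, then $\mathbb E\big(\sum_jh(x_j)\big)^2\le C\varrho^2\|h\|_2^2$.*

*Proof.* Let $m_j$ count the particles within distance $\sqrt3$ of $x_j$, including $x_j$ itself. The Cauchy–Schwarz inequality and translation invariance give

$$
\mathbb E\Big(\sum_jh(x_j)\Big)^2\le\mathbb E\sum_jh(x_j)^2m_j=L^{-3}\|h\|_2^2\ \mathbb E\sum_jm_j .
$$

By (5.1) and $E_L\le\mathfrak bN$, the last expectation is at most $C\varrho N$. ∎

*Proof of Theorem 2.6.*

*The ring.* Write a point as $x=(x^1,x^2,x^3)$, and put $\zeta=|(x^1,x^2)|+ix^3$ and $\sigma=(\varrho R)^{-1}$. Let $\chi$ be a smooth cutoff equal to one for $|x|\le2R$ and to zero for $|x|\ge3R$, with $|\nabla\chi|\le C/R$. Define

$$
\vartheta=-\operatorname{Arg}\frac{\zeta-R}{\zeta+R},\qquad\phi=\min\Big\{1,\frac{|\zeta-R|}\sigma\Big\}\,e^{i\chi\vartheta}.
$$

The angle $\vartheta$ jumps by $2\pi$ across the disc of radius $R$ in the plane $x^3=0$, so $\phi$ is Lipschitz. It equals one for $|x|\ge3R$, and hence defines a function on $\Lambda_L$.

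We have $|\nabla\phi|\le C/\max\{\sigma,|\zeta-R|\}$. Summing over a grid of unit cubes $Q$ in the second estimate, we obtain

$$
\int|\nabla\phi|^2\le CR\log(\varrho R),\qquad\sum_Q\|\nabla\phi\|_{L^2(Q)}\le C\big(R^2+R\sqrt{\log(\varrho R)}\big)\le CR^2 . \tag{7.1}
$$

Along a vertical line, the absolutely continuous part of $\partial_3(\chi\vartheta)$ integrates to $2\pi$ if the line meets the disc, and to zero otherwise. Therefore

$$
\int\operatorname{Im}(\bar\phi\,\partial_3\phi)=2\pi^2R^2+O(R\sigma). \tag{7.2}
$$

*The trial state.* Let $F(X)=\prod_j\phi(x_j)$. The core $\{|\phi|<1\}$ has volume $O(R\sigma^2)$. By translation invariance, it contains a particle with probability at most $C/R$. Thus $1-C/R\le\|F\Psi_L\|^2\le1$.

The ground-state representation and (7.1) give

$$
\langle F\Psi_L,(H_L-E_L)F\Psi_L\rangle=\mathbb E|\nabla F|^2\le C\varrho R\log(\varrho R). \tag{7.3}
$$

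Let $P=-i\sum_j\nabla_j$ be the total momentum and put $G=\sum_j|\nabla\phi(x_j)|$. Lemma 7.1, Minkowski's inequality and (7.1) give $(\mathbb EG^2)^{1/2}\le C\varrho R^2$. Since $P\Psi_L=0$, it follows that

$$
\|PF\Psi_L\|\le C\varrho R^2 . \tag{7.4}
$$

Moreover,

$$
\langle F\Psi_L,P_3F\Psi_L\rangle=\mathbb E\sum_j\operatorname{Im}(\bar\phi\,\partial_3\phi)(x_j)\prod_{k\ne j}|\phi(x_k)|^2 .
$$

The product equals one unless the core is occupied. Replacing it by one therefore changes the expectation by at most $(\mathbb EG^2)^{1/2}(C/R)^{1/2}$. By (7.2), for $R$ large,

$$
\langle F\Psi_L,P_3F\Psi_L\rangle\ge c\varrho R^2 . \tag{7.5}
$$

*The spectrum.* Consider the joint spectral measure of $(H_L-E_L,P)$ in the normalised state $F\Psi_L$. By (7.4), (7.5) and the Cauchy–Schwarz inequality, the event $P_3\ge c\varrho R^2/2$ has probability at least some $c_1>0$.

By Markov's inequality, (7.3) and (7.4), there is a constant $C'$ such that each of the events

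$$
|P|>C'\varrho R^2,\qquad H_L-E_L>C'\varrho R\log(\varrho R)
$$

has probability less than $c_1/3$. Some joint eigenvalue therefore satisfies all the required bounds.

For fixed $R$, these momenta lie in a compact set independent of $L$. Any limit point $p_R$ satisfies $|p_R|\ge c\varrho R^2$ and $\epsilon(p_R)\le C\varrho R\log(\varrho R)$. Letting $R\to\infty$ proves the last assertion. ∎
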